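\documentclass[a4paper]{amsart}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nes}{\|\ve\|_*}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\title[Blow-up for 2d-NLS with point interaction]{On blow-up laws and the critical mass for the cubic 2d-nonlinear Schr\"odinger equation with point interaction}
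\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55; 35B44}
\keywords{nonlinear Schr\"odinger equation, point interaction, blow-up rate, log-log law, minimal mass}

\begin{document}

\begin{abstract}
We describe singularity formation for the $L^2$-critical nonlinear Schr\"odinger equation in the plane with a point interaction. At every mass slightly above that of the free ground state, we construct solutions blowing up at the new rate $|\ln(T-t)|^{1/4}(T-t)^{-1/2}$, with an explicit universal constant. They lie on the boundary of an open set of solutions obeying the log-log law. For even solutions of nearly critical mass, these two laws are the only ones below $|\ln(T-t)|^{\theta}(T-t)^{-1/2}$, $\theta<1/2$. Finally, all radial solutions with exactly the critical mass are global, although the interaction is attractive and the energy is unbounded from below at this mass.
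\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with blow-up for the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
 i\pt_tu=-\Delta_\al u-|u|^2u,\quad (t,x)\in\R\times\R^2,
\end{equation}
where $\al\in\R$ and $-\Delta_\al$ denotes the point interaction at the origin.

The linear theory of point interactions is presented in \cite{AGHH}. For NLS with the power $|u|^{p-1}u$, the Cauchy problem was solved in the operator domain in \cite{CFN} and in the energy space by Fukaya, Georgiev, and Ikeda \cite{FGI}. Ground states were constructed in \cite{FGI,ABCT}, and their uniqueness was proved in \cite{F}. According to \cite{FGI}, ground states of large frequency are unstable for $p>3$ and stable for $p\le3$. The stability at $p=3$ is due to the interaction, which breaks the critical scaling by a logarithm. It raises the question of what the interaction does to critical collapse. Finco and Noja \cite{FN} proved blow-up for $p>3$. Their virial identity contains an additional positive term, and negative energy does not imply blow-up. We know of no earlier description of a singularity located at the interaction when $p=3$.

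Without interaction, the theory is organized around the positive radial solution $Q$ of $-\Delta Q+Q-Q^3=0$. Solutions with smaller mass than $Q$ are global \cite{W83}, and at the mass of $Q$ the only finite time blow-up solution, up to symmetries, is the pseudo-conformal one, with rate $(T-t)^{-1}$ \cite{M93}. For slightly larger mass, Merle and Rapha\"el \cite{MR05,MR03,MR04,MR06} established the stable log-log law (see also \cite{P}), and every other blow-up solution has rate at least $(T-t)^{-1}$ \cite{R}. Solutions with rate $(T-t)^{-1}$ occur on the boundary of the log-log set \cite{MRS}. For larger masses, see \cite{MaR,KK}.

Attractive singular perturbations typically produce minimal mass blow-up solutions with a modified power rate. This is known for the delta potential on the line and on star graphs \cite{TX,GLR} and for singular potentials \cite{Ma}, as well as for a focusing subcritical power \cite{LMR}. We shall see that the planar point interaction behaves differently.

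Let us fix the setting. Let $G$ be the Green function of $1-\Delta$ on $\R^2$. The energy space is
\[
 H^1_\al=\{v=f+qG\colon f\in H^1(\R^2),\ q\in\mathbb C\}.
\]
We call $q=q_v$ the charge of $v$, and write $\|\cdot\|$ for the $L^2$-norm and $\ip uv=\Re\int u\bar v$. For $\beta\in\R$ let $H_\beta$ be the operator associated with the form
\begin{equation}\label{form}
 \fa_\beta(v)=\|f\|_{H^1}^2+\beta|q|^2-\|v\|^2 .
\end{equation}
Then $-\Delta_\al=H_\beta$ for $\beta=-\frac1{4\pi}\ln|e_\al|$, where $e_\al<0$ is the eigenvalue of $-\Delta_\al$. As in \cite{FGI}, we set $\|u\|_{H^1_\al}^2=\ip{(-\Delta_\al+1-e_\al)u}{u}$. Equation \eqref{NLS} is locally well-posed in $H^1_\al$ and conserves
\[
 M(u)=\|u\|^2,\qquad E(u)=\tfrac12\ip{-\Delta_\al u}{u}-\tfrac14\|u\|_{L^4}^4 .
\]
If the maximal time $T$ is finite, then $\|u(t)\|_{H^1_\al}\to\infty$ as $t\to T$. A function is called even if $u(-x)=u(x)$.

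Our first result classifies blow-up rates.

\begin{theorem}\label{thm:class}
There exists $a^*>0$ with the following property. Let $u$ be an even solution of \eqref{NLS} with $M(u)<M(Q)+a^*$ which blows up at $T<\infty$. Assume that $\|u(t)\|_{H^1_\al}\ls|\ln(T-t)|^\theta(T-t)^{-1/2}$ near $T$ for some $\theta<1/2$. Then, as $t\to T$, either
\begin{equation}\label{LL}
 \|u(t)\|_{H^1_\al}^2\sim\frac{\|Q\|^2}{2\pi}\,\frac{\ln|\ln(T-t)|}{T-t},
\end{equation}
or
\begin{equation}\label{AL}
 \|u(t)\|_{H^1_\al}^2\sim\frac{\|Q\|^2\,\|xQ\|}{8\sqrt\pi\,Q(0)}\,\frac{|\ln(T-t)|^{1/2}}{T-t}.
\end{equation}
\end{theorem}

We call \eqref{AL} the \emph{anomalous law}. It falls in the range of rates which \cite{R} forbids for the free equation, and yet its constant does not depend on $\al$. The second result shows that both laws occur.

\begin{theorem}\label{thm:exist}
Let $\mathcal U$ be the set of even data with $M(u_0)<M(Q)+a^*$ whose solutions blow up in finite time and satisfy \eqref{LL}.
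\begin{itemize}
\item The set $\mathcal U$ is open in the even subspace of $H^1_\al$.
\item For every $M_0\in(M(Q),M(Q)+a^*)$ there exists a radial $u_0\in H^1_\al$ of mass $M_0$ whose solution blows up in finite time and satisfies \eqref{AL}. Moreover, $u_0$ is a limit in $H^1_\al$ of radial elements of $\mathcal U$ of mass $M_0$.
\end{itemize}
\end{theorem}

The third result decides the remaining value of the mass. Together with Theorem~\ref{thm:exist}, it gives the sharp mass condition for global existence in the radial class.

\begin{theorem}\label{thm:min}
Every radial solution of \eqref{NLS} in $H^1_\al$ with $M(u)\le M(Q)$ is global.
\end{theorem}

\begin{remark}
As in the log-log theory for the free equation, we use the spectral property of $Q$, stated as Proposition~\ref{prop:SP}. Its published proof in dimension two \cite{FMR} is numerically assisted. We do not decide whether rates faster than those allowed in Theorem~\ref{thm:class} occur above the critical mass. Without symmetry, one expects minimal mass blow-up away from the origin; compare \cite{BGG}.
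\end{remark}

Here is the idea of the proofs. A bubble of width $\lam$ feels the interaction through the coupling constant $g=2\pi/\ln(1/\lam)$. In the time $ds=dt/\lam^2$, a formal reduction in the spirit of \cite{FP} gives
\[
 \frac{\lam_s}\lam=-b,\qquad b_s=-\frac{\kappa g^2}{4\pi},\qquad g_s=-\frac{bg^2}{2\pi},\qquad\text{where }\kappa\coloneqq\frac{4Q(0)^2}{\|xQ\|^2}.
\]
The first integral $b^2-\kappa g$ is proportional to the mass of the bubble minus $M(Q)$. If it is negative, the collapse stops. If it is positive, radiation eventually dominates and produces \eqref{LL}. The separatrix $b^2=\kappa g$ gives \eqref{AL}.

The decomposition, the local virial identity, and the use of the mass flux come from Merle and Rapha\"el \cite{MR03,MR06}. As in \cite{RS,LMR}, the perturbation is built into the profile. Three points need further arguments.
\begin{itemize}
\item The virial inequality controls $b^2-\kappa g$ from one side only. For the other side we use a local mass whose weight has the two scales $b^{-1/2}$ and $b^{-3/2}$. It dissipates fast enough to follow the separatrix (Lemma~\ref{lem:lyap}).
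\item To obtain \eqref{LL} in the presence of the interaction, we bound the radiation from below by testing the equation against a growing solution of the linear self-similar equation.
\item The separatrix formally has mass $M(Q)$, so the reduced system predicts a minimal mass blow-up solution. The obstruction is smaller than every power of $g$. We detect it by a virial identity with an exponential weight, in the spirit of \cite{FH} and of the nonexistence of self-similar solutions in \cite{MR04}. The regularity needed for this comes from separating incoming and outgoing waves, as in \cite{KLVZ}.
\end{itemize}

Section~\ref{sec:2} contains preliminary inequalities, Section~\ref{sec:3} the profile, and Section~\ref{sec:4} the modulation estimates. The two regimes are analyzed in Sections~\ref{sec:5} and~\ref{sec:6}. Theorems~\ref{thm:class} and~\ref{thm:exist} are proved in Section~\ref{sec:7}, and Theorem~\ref{thm:min} in Section~\ref{sec:8}. Appendix~\ref{sec:A} recalls properties of the flow, and Appendix~\ref{sec:B} proves regularity away from the origin.

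\section{Preliminaries}\label{sec:2}

The statements above are invariant under $u\mapsto\mu u(\mu^2t,\mu x)$, which multiplies $e_\al$ by $\mu^2$. We therefore assume $e_\al=-1$, that is, $-\Delta_\al=H_0$. For $0<\lam<1$ we always write
\[
 \ell=\ln(1/\lam),\qquad g=2\pi/\ell,\qquad\beta=1/g .
\]
Let $E_\beta(v)=\frac12\fa_\beta(v)-\frac14\|v\|_{L^4}^4$. If $v(y)=\lam e^{-i\gamma}u(\lam y)$, then (see \cite{FGI,FN})
\begin{equation}\label{scale}
 \fa_\beta(v)=\lam^2\fa_0(u),\qquad E_\beta(v)=\lam^2E(u),\qquad|q_v|=\lam|q_u|.
\end{equation}
Let $r=|y|$ and $\Lam=1+y\cdot\nabla$. The operator $\Lam$ is skew-symmetric, and $\ip{\Lam v}{r^2v}=-\|yv\|^2$. Differentiation of the scaling law gives
\begin{equation}\label{poho}
 \ip{E_\beta'(v)}{\Lam v}=2E_\beta(v)+\frac{|q_v|^2}{4\pi}\qquad\text{if }v,\Lam v\in H^1_\al .
\end{equation}
For $v=f+qG$ and $Z\in H^2$, \eqref{form} gives
\begin{equation}\label{regtest}
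 \ip{(H_\beta+1)v}{Z}=\ip f{(1-\Delta)Z}=\ip v{(1-\Delta)Z}-\Re\bigl(q\overline{Z(0)}\bigr).
\end{equation}
Remainders $\ve=f+qG$ will be measured by
\[
 \nes^2=\|\nabla f\|^2+\int|f|^2e^{-r}+\beta|q|^2 .
\]
In particular $|q|\le\sqrt g\nes$.

\begin{lemma}\label{lem:hardy}
For $g\le1$, $R\ge2$, and $2\le k<\infty$,
\begin{gather*}
 \int_{r\le R}|\ve|^2\ls R^2\ln R\,\nes^2,\qquad\|\ve\|_{L^k(r\le R)}\ls_kR^2\nes,\\
 \|\langle y\rangle^{-2}\ve\|+\|\langle y\rangle^{-2}\Lam\ve\|+\|\nabla\ve\|_{L^2(r\ge1)}\ls\nes,\\
 \fa_\beta(\ve)=\|\nabla f\|^2+\beta|q|^2+O(\sqrt g\nes^2),\qquad\|\ve\|_{L^4}^4\ls(\|\ve\|^2+|q|^2)\nes^2 .
\end{gather*}
\end{lemma}

\begin{proof}
The circular mean $f_0$ of $f$ satisfies $|f_0(r)|^2\ls(1+|\ln r|)\|f\|_*^2$ and $\|(f-f_0)/r\|\le\|\nabla f\|$. This gives the first bound. The others follow from it, the local Sobolev and Gagliardo--Nirenberg inequalities, the exponential decay of $G,\Lam G\in L^k$, and the formula $\fa_\beta(\ve)=\|\nabla f\|^2+\beta|q|^2-2\ip f{qG}-\|qG\|^2$.
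\end{proof}

Let $\cL_+=-\Delta+1-3Q^2$ and $\cL_-=-\Delta+1-Q^2$. Recall that $\|\nabla Q\|=\|Q\|$, that $\cL_+\Lam Q=-2Q$, and that $\cL_+$ has trivial radial kernel \cite{K}. We write $f=f_1+if_2$.

\begin{proposition}[Spectral property \cite{FMR}; see also \cite{YRZ}]\label{prop:SP}
Let
\[
 B(f)=\|\nabla f\|^2+\int Q\,(y\cdot\nabla Q)(3f_1^2+f_2^2).
\]
There exists $c>0$ such that $B(f)\ge c\|f\|_*^2$ for all $f\in H^1(\R^2)$ with $f_1\perp Q,\Lam Q,y_jQ$ and $f_2\perp\Lam Q,\Lam^2Q,\pt_jQ$ for $j=1,2$.
\end{proposition}

The following consequences are standard (compare \cite{MR03,MR06}). Put
\begin{gather*}
 \Pi(f)=\ip{f_1}Q^2+\ip{f_1}{r^2Q}^2+\ip{f_2}{\Lam Q}^2+\ip{f_2}{\Lam^2Q}^2,\\
 \widetilde B(f)=B(f)-\|\Lam Q\|^{-2}\ip{f_1}{\cL_+\Lam^2Q}\ip{f_1}{\Lam Q}.
\end{gather*}

\begin{lemma}\label{lem:coer}
There exist absolute constants $c,C,R_0>0$ such that, for even $f\in H^1$ and $0\le\chi\le1$ with $\chi=1$ on $\{r\le R_0\}$,
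\begin{gather}
 \widetilde B(f)\ge c\|f\|_*^2-C\Pi(f),\label{coer1}\\
 \|\nabla f\|^2+\int\chi|f|^2-\int Q^2(3f_1^2+f_2^2)\ge c\Bigl(\|f\|_*^2+\int\chi|f|^2\Bigr)-C\Pi(f).\label{coer2}
\end{gather}
\end{lemma}

\begin{proof}
The operator $-\Delta+3Qy\cdot\nabla Q=\frac12[\cL_+,\Lam]$ maps $\Lam Q$ to $\frac12\cL_+\Lam^2Q+\Lam Q$, and $\ip{\Lam Q}{\cL_+\Lam^2Q}=2\|\Lam Q\|^2$. Hence $\Lam Q$ is in the kernel of $\widetilde B$. If $\Pi(f)=0$, write $f=f'+a\Lam Q$ with $f_1'\perp\Lam Q$. Then $\widetilde B(f)=B(f')\ge c\|f'\|_*^2$, and $f_1\perp r^2Q$ gives $|a|\ls\|f'\|_*$. A finite dimensional correction yields \eqref{coer1}.

By \cite{W85}, $\ip{\cL_+f_1}{f_1}+\ip{\cL_-f_2}{f_2}\ge c\|f\|_{H^1}^2-C\Pi(f)$ for even $f$. Apply this to $\zeta(y/R_0)f$, where $\zeta$ is a radial cutoff supported in the unit ball. With $N=\|\nabla f\|^2+\int\chi|f|^2$, the left side of \eqref{coer2} is then at least $c\int Q^2|f|^2-C\Pi(f)-CN/R_0$. It is also at least $N-3\int Q^2|f|^2$. A convex combination gives \eqref{coer2} for large $R_0$.
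\end{proof}

\section{Construction of the profile}\label{sec:3}

In this section we deform $Q$ in the two parameters $b$ and $g$. Let $0<\eta\le\eta_0\coloneqq10^{-3}$. From now on, constants may depend on $\eta$ unless they are called absolute. Choose $z_\eta\in(1,4)$ with $\int_0^{\sqrt{z_\eta}}\sqrt{1-t^2/4}\,dt\ge(1-\eta/4)\pi/2$. Choose a smooth nondecreasing $W\colon[0,\infty)\to[0,1)$, constant on $[4,\infty)$, with $W(z)=z/4$ for $z\le z_\eta$. We set $W_b=W(b^2r^2)$ and
\[
 \varphi(r)=\Bigl(1-\frac\eta4\Bigr)\int_0^r\sqrt{1-W_b},\qquad\Gamma=e^{-(1-\eta)\pi/|b|},\qquad c_1=\frac{\|yQ\|^2}4 .
\]
Let $\omega(y)=(1+|\ln r|)e^{-cr}$, with $c>0$ small.

\begin{lemma}\label{lem:P}
For small $|b|$ and $g\ge0$ there exists a real radial function $P=f_P+gf_P(0)G$, of class $C^1$ in $(b,g)$, such that
\begin{equation}\label{eqP}
 (1-\Delta)f_P=W_bP+P^3,\qquad\|f_P-Q\|_{H^2}\ls b^2+g .
\end{equation}
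It satisfies $|P|+|\Lam P|+|\pt_gP|\ls\omega$, $|\pt_bP|\ls|b|\omega$, $|P|+|\nabla P|\ls e^{-\varphi}$ for $r\ge1$, and
\begin{equation}\label{massP}
 \|P\|^2-\|Q\|^2=c_1(b^2-\kappa g)+O(b^4+g^2).
\end{equation}
\end{lemma}

\begin{proof}
The operators $\cL_+-W_b\colon H^2_{\rm rad}\to L^2_{\rm rad}$ are uniformly invertible for small $b$. Otherwise there are $b_n\to0$ and $h_n$ of unit norm with $(\cL_+-W_{b_n})h_n\to0$. Weak limits of $h_n$ lie in the radial kernel of $\cL_+$, so $Q^2h_n\to0$ in $L^2$. Since $\sup W<1$, this forces $h_n\to0$ in $H^2$, a contradiction.

For $h=f_P-Q$, equation \eqref{eqP} reads
\[
 (\cL_+-W_b)h=W_bQ+gf_P(0)W_bG+P^3-Q^3-3Q^2h .
\]
The right side is $O(b^2+g+\|h\|_{H^2}^2)$ in $L^2$, with Lipschitz constant $O(g+\|h\|_{H^2})$. The contraction principle gives $h$. For $b\neq0$ the implicit function theorem gives differentiability.

Take $r_0$ large. On $\{r\ge r_0\}$ the function $P$ is uniformly small, and $\varphi''=O(b)$, so
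\[
 (-\Delta+1-W_b-3P^2)e^{-j\varphi}\ge ce^{-j\varphi},\qquad j=\tfrac12,1 .
\]
The comparison principle gives $|P|\ls e^{-\varphi}$, and integration of the radial equation gives the bounds on $\nabla P$ and $\Lam P$. Since $|\pt_bW_b|\ls|b|r^2$, the differentiated equations give $\|\pt_bf_P\|_{H^2}\ls|b|$ and $\|\pt_gf_P\|_{H^2}\ls1$. Comparison with $e^{-\varphi/2}$ gives the pointwise bounds. These bounds and the strong continuity of $W_b$ show that the derivatives are continuous at $b=0$.

Finally, $\cL_+(P-Q)=W_bP+gf_P(0)\delta_0+3Q(P-Q)^2+(P-Q)^3$ in distributions. Testing with $\Lam Q$ gives $2\ip Q{P-Q}=c_1b^2-gQ(0)^2+O(b^4+g^2)$, which implies \eqref{massP}.
\end{proof}

We define
\[
 \Sigma=\Sigma_{b,g}=e^{-ibr^2/4}P,\qquad S'(v)=E_\beta'(v)+v-ib\Lam v .
\]
By \eqref{eqP}, $(H_\beta+1-W_b)P=P^3$. Hence
\[
 \Psi\coloneqq S'(\Sigma)=(W_b-b^2r^2/4)\Sigma .
\]
On the support of $\Psi$ we have $\varphi\ge(1-\eta/2)\pi/(2|b|)$. Together with \eqref{poho}, this yields
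\begin{equation}\label{Psi}
\begin{gathered}
 |\Psi|\ls\Gamma^{1/2}\omega,\qquad|\ip\Psi{\Lam\Sigma}|\ls\Gamma,\\
 q_\Sigma=g\bigl(Q(0)+O(b^2+g)\bigr),\qquad|E_\beta(\Sigma)|\ls g^2+\Gamma .
\end{gathered}
\end{equation}

\begin{remark}
By \eqref{massP} and \eqref{Psi}, the multiple of $\Sigma_{0,g}$ with mass $M(Q)$ has $E_\beta=-\frac12Q(0)^2g+O(g^2)$. Since $g/\lam^2\to\infty$, the energy $E$ is unbounded from below at mass $M(Q)$.
\end{remark}

\section{Modulation estimates}\label{sec:4}

In this section we justify the reduced system as a set of inequalities. We fix a small absolute constant $\nu_0$, and then a small $\nu_\eta$ depending on $\eta$.

\begin{definition}
An even solution is \emph{$\eta$-modulated} on an interval if there exist $C^1$ functions $\lam,\gamma,b$ such that
\[
 v(y)\coloneqq\lam e^{-i\gamma}u(t,\lam y)=\Sigma_{b,g}+\ve,\qquad\ve=f+qG,
\]
where $|b|+g+\nes\le\nu_\eta$, $\|\ve\|\le\nu_0$, $\lam^2|E(u)|\le g^3$, and
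\begin{equation}\label{orth}
 \ip\ve{r^2\Sigma}=\ip\ve{i\Lam\Sigma}=\ip\ve{i\Lam^2Q}=0 .
\end{equation}
\end{definition}

We write $o(1)$ for a quantity which tends to zero with $|b|+g+\nes$. By \eqref{scale},
\begin{equation}\label{norm}
 \lam^2\|u\|_{H^1_\al}^2=\|Q\|^2+o(1).
\end{equation}
Consider the relatively open set
\[
 \cT_K=\{u\text{ even}\colon M(u)<M(Q)+a^*,\ \|u\|_{H^1_\al}>K(1+|E(u)|)\}.
\]

\begin{lemma}\label{lem:dec}
Solutions with $M(u)<M(Q)$ are global. If $a^*$ is small and $K$ is large, then a solution is $\eta_0$-modulated, with $\|\ve\|\le\nu_0/2$, while it stays in $\cT_K$. The parameters are continuous functions on $\cT_K$. If moreover $|b|+g+\nes\to0$ as $t\to T$, then for every $\eta\le\eta_0$ the solution is $\eta$-modulated near $T$.
\end{lemma}

\begin{proof}
Let $u\in\cT_K$, choose $\lam$ with $\lam^2\fa_0(u)=\|Q\|^2$, and write $\lam u(\lam\cdot)=f+qG$. By \eqref{form}, $\|f\|_{H^1}^2+\beta|q|^2\ls1$. Up to errors which vanish as $K\to\infty$, we have $\|f\|^2=M(u)$ and
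\[
 \|Q\|^2=\|\nabla f\|^2+\beta|q|^2=\tfrac12\|f\|_{L^4}^4\le\frac{\|f\|^2}{\|Q\|^2}\|\nabla f\|^2
\]
by the sharp Gagliardo--Nirenberg inequality \cite{W83}. This does not use evenness, and proves the first assertion. It also shows that $\beta|q|^2$ is small and that $f$ is an almost optimizer. By compactness of optimizing sequences (see, e.g., \cite{MR05}), $f$ is close in $H^1$ to some $e^{i\gamma}Q(\cdot-y_0)$, and $y_0$ is small because $f$ is even.

At $v=Q$ and $b=g=0$, the derivatives of $\ve$ in $(\ln\lam,b,\gamma)$ are $\Lam Q$, $ir^2Q/4$, and $-iQ$. The Jacobian of \eqref{orth} is triangular, with diagonal entries $-\|yQ\|^2$, $-c_1$, and $\|\Lam Q\|^2$. The dependence of $g$ on $\ln\lam$ contributes $O(g^2)$. By Lemma~\ref{lem:hardy}, the implicit function theorem needs only the smallness of $g+\|v-Q\|_*$. This proves the remaining assertions. The parameters are $C^1$ in time because the test functions in \eqref{orth} belong to $H^1_\al$.
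\end{proof}

In the rest of this section $u$ is $\eta$-modulated. We write $E_\beta(\Sigma+\ve)=E_\beta(\Sigma)+\ip{E_\beta'(\Sigma)}\ve+E_2$. By Lemma~\ref{lem:hardy},
\begin{equation}\label{E2}
 2E_2=\|\nabla f\|^2+\beta|q|^2-\int Q^2(3f_1^2+f_2^2)-\tfrac12\|\ve\|_{L^4}^4+o(1)\nes^2 .
\end{equation}
The quartic term is at most $(C\nu_0^2+o(1))\nes^2$ with $C$ absolute. We choose $\nu_0$ so that it is absorbed in Lemma~\ref{lem:coer}. Since $E_\beta'(\Sigma)=\Psi-\Sigma+ib\Lam\Sigma$, \eqref{scale} and \eqref{orth} give
\begin{equation}\label{Sve}
 \ip\Sigma\ve=E_2+O(g^2+\Gamma+\Gamma^{1/2}\nes),\qquad\Pi(f)\le o(1)\nes^2+C(g^4+\Gamma^2).
\end{equation}

\begin{lemma}\label{lem:mass}
Let $0\le\chi\le1$ with $\chi=1$ on $\{r\le|b|^{-1/2}\}$. Put
\[
 \mu=\int\chi|v|^2-M(Q),\qquad N=\nes^2+\int\chi|\ve|^2 .
\]
Then $cN-C(b^4+g^2)\le\mu-c_1(b^2-\kappa g)\le CN+C(b^4+g^2)$.
\end{lemma}

\begin{proof}
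By \eqref{massP}, \eqref{Sve}, and the decay of $\Sigma$, the middle term is $2E_2+\int\chi|\ve|^2+O(b^4+g^2)$. Apply \eqref{E2} and \eqref{coer2}.
\end{proof}

We introduce $ds=dt/\lam^2$, $m_1=\lam_s/\lam+b$, $m_2=\gamma_s-1$, and $D=\nes^2+g^2+\Gamma$. Then
\begin{equation}\label{eqv}
 iv_s=S'(v)+m_2v+im_1\Lam v,\qquad\ell_s=b-m_1,\qquad g_s=-\frac{g^2}{2\pi}(b-m_1).
\end{equation}

\begin{proposition}\label{prop:mod}
We have $|b_s|+|m_1|+m_2^2\ls D$ and
\begin{equation}\label{vir}
 b_s\ge c\nes^2-\frac{\kappa}{4\pi}g^2-C(b^2+g)g^2-C\Gamma .
\end{equation}
\end{proposition}

\begin{proof}
Write $S'(\Sigma+\ve)=\Psi+\mathcal M\ve-R$, where $\mathcal M$ is real-linear and symmetric, and $R=2\Sigma|\ve|^2+\overline\Sigma\ve^2+|\ve|^2\ve$. We linearize at $\Sigma$ the identities
\[
 \ip{S'(v)}{\Lam v}=2E_\beta(v)+\frac{|q_v|^2}{4\pi},\qquad\ip{S'(v)}{ir^2v}=-2\ip{i\Lam v}v+b\|yv\|^2,
\]
first in directions in $C_c^\infty+\mathbb CG$, and then in all directions by density. Using \eqref{scale} and \eqref{orth}, we obtain
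\begin{align*}
 \ip{\Psi+\mathcal M\ve}{\Lam\Sigma}&=2\lam^2E-2E_2+\frac{q_\Sigma^2+2q_\Sigma\Re q}{4\pi}-\ip\Psi{\Lam\ve},\\
 \ip{\Psi+\mathcal M\ve}{ir^2\Sigma}&=-\ip\Psi{ir^2\ve}.
\end{align*}
A computation gives $\ip{i\Sigma_s}{\Lam\Sigma}=-\frac14(b\|yP\|^2)_s$, and \eqref{orth} gives $\ip{i\ve_s}{\Lam\Sigma}=\ip{i\Lam\ve}{\Sigma_s}$. Thus, testing \eqref{eqv} with $\Lam\Sigma$,
\begin{equation}\label{t1}
\begin{aligned}
 \tfrac14(b\|yP\|^2)_s={}&2E_2+\ip R{\Lam\Sigma}-m_2\ip\ve{\Lam\Sigma}-\frac{q_\Sigma^2+2q_\Sigma\Re q}{4\pi}\\
 &-2\lam^2E+\ip\Psi{\Lam\ve}+\ip{i\Lam\ve}{\Sigma_s-m_1\Lam\Sigma}.
\end{aligned}
\end{equation}
The left side is $(c_1+O(b^2+g))b_s+O(|bg_s|)$.

Next we test with $ir^2\Sigma$. By \eqref{orth}, the left side of \eqref{eqv} contributes $\frac12(\|yP\|^2)_s-\ip\ve{r^2\Sigma_s}$, and the coefficient of $m_1$ is $-\|yQ\|^2+o(1)$. Hence
\[
 |m_1|\ls o(1)|b_s|+|g_s|+|m_2|\nes+\nes^2+\Gamma .
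\]
Testing with $\Lam^2Q$ and using \eqref{regtest}, we get
\[
 m_2=\|\Lam Q\|^{-2}\ip{f_1}{\cL_+\Lam^2Q}+o(1)\nes+O(|b_s|+|g_s|+|m_1|+\Gamma^{1/2}).
\]
These three relations and $|g_s|\ls g^2(|b|+|m_1|)$ give $|b_s|+|m_1|+m_2^2\ls D$.

Now $\ip R{\Lam\Sigma}=\int Q\Lam Q(3f_1^2+f_2^2)+o(1)\nes^2$ and $|q_\Sigma q|\ls g^{3/2}\nes$. By \eqref{E2}, the right side of \eqref{t1} equals
\[
 \widetilde B(f)+\beta|q|^2-\tfrac12\|\ve\|_{L^4}^4-\frac{q_\Sigma^2}{4\pi}+o(1)\nes^2+O\bigl(g^3+(g^{3/2}+\Gamma^{1/2})\nes\bigr).
\]
We conclude by \eqref{coer1}, \eqref{Sve}, \eqref{Psi}, and $Q(0)^2=c_1\kappa$.
\end{proof}

In particular $|m_1|\le C_0b_s+C(g^2+\Gamma)$ for some $C_0$. Therefore $\ell_\pm\coloneqq\ell\pm C_0b$ satisfy
\begin{equation}\label{lpm}
 (\ell_+)_s\ge b-C(g^2+\Gamma),\qquad(\ell_-)_s\le b+C(g^2+\Gamma).
\end{equation}
When $T<\infty$ we write $\tau=T-t$ and $L=|\ln\tau|$. Since $(\lam^2)_t=-2\ell_s$ is bounded, a blow-up solution satisfies, near $T$,
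\begin{equation}\label{basic}
 \lam^2\ls\tau,\qquad g\ls1/L,\qquad\ell\ls s\to\infty .
\end{equation}

\section{Monotonicity near the separatrix}\label{sec:5}

In this section we fix $\sigma\in[3/4,1)$ and consider an $\eta$-modulated solution with $g$ small depending on $\sigma$. On any interval where $b\ge g^\sigma$, \eqref{lpm} gives
\begin{equation}\label{lmon}
 (\ell_+)_s\ge(1-o(1))b,\qquad(\ell_-)_s\le(1+o(1))b,\qquad\lam(s')\le2\lam(s)\quad(s\le s').
\end{equation}
We measure the distance to the separatrix by
\[
 \delta=b^2-\kappa g-g^{3/2}.
\]

\begin{lemma}\label{lem:delta}
Whenever $g^\sigma\le b\le g^{1/3}$,
\begin{equation}\label{deltas}
 \delta_s\ge cb\,(\nes^2+g^{5/2}).
\end{equation}
If $b>0$ and $\delta>0$ at some time, the same holds at all later times. If in this case $g\to0$, then $b^2/g\to\infty$.
\end{lemma}

\begin{proof}
In $2bb_s-\kappa g_s$, the terms $\pm\kappa bg^2/(2\pi)$ cancel. By Proposition~\ref{prop:mod},
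\[
 \delta_s\ge2cb\nes^2+\frac3{4\pi}bg^{5/2}-Cb(b^2+g)g^2-Cb\Gamma-Cg^2D,
\]
which gives \eqref{deltas}. The function $b$ cannot vanish while $\delta>0$, and \eqref{deltas} excludes a first zero of $\delta$.

Let $\delta(s_0)>0$ and $s>s_0$. If $b\le g^{1/3}$ on $[s_0,s]$, then $\delta(s)\ge\delta(s_0)$. Otherwise let $s'\le s$ be the last time with $b\ge g^{1/3}$. Then $\delta(s)\ge\delta(s')\gtrsim g(s')^{2/3}\gtrsim g(s)^{2/3}$. This proves the last assertion.
\end{proof}

The next lemma bounds the increase of $\delta$. For a large constant $K_1$, put
\[
 r_b=K_1b^{-1/2},\qquad\chi=\exp\bigl(-b^{3/2}(r-r_b)_+\bigr),\qquad n=\mu-c_1\delta,
\]
with $\mu$ and $N$ as in Lemma~\ref{lem:mass}.

\begin{lemma}\label{lem:lyap}
Suppose that $b\ge g^\sigma$ and $\delta\le0$ on an interval starting at $s_0$. Then, for $s\le s'$ in this interval,
\begin{gather}
 \nes^2\ls n\ls\bigl(1+n(s_0)g(s_0)^{-3/2}\bigr)g^{3/2},\label{nbound}\\
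 \delta(s')\le\delta(s)+2n(s)/c_1 .\label{dbound}
\end{gather}
If moreover $g\to0$ at the end of the interval, then $b^2=\kappa g+O(g^{3/2})$ and $\nes\to0$.
\end{lemma}

\begin{proof}
Since $b^2\ls g$, Lemma~\ref{lem:mass} gives $n\simeq N+g^{3/2}$. The weight is constant near the origin, so local conservation of mass reads
\begin{equation}\label{flux}
 \mu_s=2\Im\int\bar v\,\nabla\chi\cdot\nabla v+\int\bigl(b_s\pt_b\chi+(b-m_1)y\cdot\nabla\chi\bigr)|v|^2 .
\end{equation}
For $r>r_b$, the coefficient of $|v|^2$ is $-b^{3/2}r\chi\,(b-m_1+\vartheta b_s/b)$ with $\vartheta\in[\frac12,\frac32]$. By Proposition~\ref{prop:mod} and $b\ge g^\sigma$,
\begin{equation}\label{shrink}
 b-m_1+\vartheta b_s/b\ge b+(c/b-C)\nes^2-C(g^2+\Gamma)/b\ge b/2 .
\end{equation}
We have $2b^{3/2}|v||\nabla v|\le\frac14b^{5/2}r|v|^2+4b^{1/2}|\nabla v|^2/r$, and $\|\Sigma\|_{H^1(r>r_b)}^2\ls g^3$. It follows that
\[
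 \mu_s\le-\frac{b^2}2\int_{r>r_b}\chi|\ve|^2+\frac{Cb}{K_1}\nes^2+Cbg^3\le-\frac{b^2}2\int_{r>r_b}\chi|\ve|^2+\frac{c_1}4\delta_s,
\]
where we used \eqref{deltas} and fixed $K_1$ large. By Lemma~\ref{lem:hardy}, $\int_{r\le r_b}|\ve|^2\ls b^{-1}|\ln b|\nes^2$. Therefore
\begin{equation}\label{nlyap}
 \Bigl(n+\frac{c_1}2\delta\Bigr)_s\le-\frac{b^2}2\int_{r>r_b}\chi|\ve|^2-\frac{c_1}4\delta_s\le-\frac{cb^2}{|\ln b|}N .
\end{equation}
As $n\ge0$, this proves \eqref{dbound}.

If $n\ell_-^{3/2}$ exceeds a large constant, then $N\gtrsim n$. By \eqref{nlyap}, $\delta_s\ge0$, and \eqref{lmon}, we then have
\[
 \bigl(\ln(n\ell_-^{3/2})\bigr)_s\le-cb\,g^\sigma/|\ln g|+Cbg<0 .
\]
This proves \eqref{nbound}. Finally, if $g\to0$ then $\delta\to0$, and \eqref{dbound} gives $0\le-\delta\ls n$.
\end{proof}

\section{The log-log regime}\label{sec:6}

In this section we treat solutions above the separatrix.

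\begin{proposition}\label{prop:LL}
Let $u$ blow up at $T<\infty$ and be $\eta$-modulated near $T$, with $b>0$ and $\delta>0$. Then, as $t\to T$, we have $\nes\to0$ and
\[
 (1-2\eta)\pi\le\liminf b\ln\ell\le\limsup b\ln\ell\le\pi+50\eta .
\]
\end{proposition}

The test function is built from the regular solution $h$ of
\[
 h''+h'/r=(1-b^2r^2/4)h,\qquad h(0)=1 .
\]
We put $\Theta=e^{(\pi/2+5\eta)/b}$.

\begin{lemma}\label{lem:h}
For small $b>0$,
\[
 |h|\ls\min\bigl(e^{(1+\eta)r},\Theta\langle r\rangle^{-1/2}\bigr),\qquad|h'|\ls\Theta\langle r\rangle^{1/2},\qquad|\pt_bh|\ls\Theta\langle r\rangle^3 .
\]
\end{lemma}

\begin{proof}
Let $U=1-b^2r^2/4$ and $k^2=|U|+\eta^2$. For any solution, $\mathcal E=h'^2+k^2h^2$ satisfies
\[
 \mathcal E'\le\bigl(2\sqrt{U_+}+2\eta+|(\ln k^2)'|\bigr)\mathcal E .
\]
The variation of $\ln k^2$ on $[0,4/b]$ is bounded, and $\int\sqrt{U_+}=\pi/(2b)$. This gives the bounds on $h,h'$ on $[0,4/b]$. For $r\ge4/b$, $\psi=\sqrt rh$ solves $\psi''+p\psi=0$, where $p=-U+1/(4r^2)\ge3$ is increasing. Thus $\psi^2+\psi'^2/p$ decreases, which gives the bounds there. The function $\pt_bh$ solves the same equation with source $-br^2h/2$, and we apply these estimates in Duhamel's formula.
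\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LL}]
All estimates are for times close to $T$.

\textbf{Step 1.} Lower bound on $b$.

Let $\xi=b^2-2\kappa g$. By Lemma~\ref{lem:delta}, $\xi/b^2\to1$, and Proposition~\ref{prop:mod} gives $\xi_s\ge-Cb\Gamma$. Hence $\bigl(e^{(1-2\eta)\pi/\sqrt\xi}\bigr)_s\ls b$. Integrating and using \eqref{lmon}, we get
\begin{equation}\label{blow}
 e^{(1-2\eta)\pi/b}\ls\ell .
\end{equation}
This is the lower bound. It implies $g^2\le\Gamma$, and so $D\le Cb_s+C\Gamma$.

\textbf{Step 2.} Mass flux.

Let $A=e^{30\eta/b}$ and $\mathcal A=\{2A\le r\le3A\}$. Let $\chi=\chi_0(r/A)$, where $\chi_0$ is smooth and nonincreasing, $\chi_0=1$ on $[0,1]$, $\chi_0=0$ on $[4,\infty)$, and $\chi_0'<0$ on $[2,3]$. Define $\mu$ and $N$ with this weight. In \eqref{flux}, the coefficient of $|v|^2$ is now $(b-m_1+30\eta b_s/b^2)\,y\cdot\nabla\chi$, and the bracket is at least $b/2$ as in \eqref{shrink}. By the Cauchy--Schwarz inequality,
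\begin{equation}\label{flux2}
 \mu_s\le-cb\int_{\mathcal A}|v|^2+\frac C{bA^2}\int_{r\ge A}|\nabla v|^2\le-cb\int_{\mathcal A}|v|^2+CA^{-3/2}D .
\end{equation}

\textbf{Step 3.} Lower bound on the radiation.

Let $Z=\zeta e^{-ibr^2/4}h$, where $\zeta=\zeta_0(r/A)$ equals $1$ for $r\le2A$ and $0$ for $r\ge3A$. By \eqref{eqv} and \eqref{regtest},
\begin{align*}
 \ip{i\ve}Z_s={}&\ip v{(-\Delta+1-ib\Lam)Z}-\ip{|v|^2v}Z-\Re q_v+m_2\ip vZ\\
 &+m_1\ip{i\Lam v}Z-\ip{i\Sigma_s}Z+b_s\ip{i\ve}{\pt_bZ}.
\end{align*}
The function $(-\Delta+1-ib\Lam)Z=-e^{-ibr^2/4}(2\nabla\zeta\cdot\nabla h+h\Delta\zeta)$ is supported in $\mathcal A$ and has $L^2$-norm $O(\Theta A^{1/2})$.

Since $\varphi'\ge4/5$ on $[0,1/b]$, splitting the integrals at $r=1/b$ and using Lemmas~\ref{lem:P} and~\ref{lem:h} gives
\[
 \|Ph\|_{L^1\cap L^2}\ls\Theta^{1/2},\qquad\ip{|\Sigma|^2\Sigma}Z=c_2+o(1),\qquad c_2\coloneqq\int Q^3I_0(r)\,dy>0,
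\]
where $I_0$ is the modified Bessel function. Hence $m_2\ip\Sigma Z$ and the part of $\ip{|v|^2v}Z$ which is linear in $\ve$ are $O(\Theta^{1/2}D^{1/2})$. We have $q_v=o(1)$. All other terms are $O(\Theta A^{10}D)$ by Lemma~\ref{lem:hardy} and Proposition~\ref{prop:mod}. Young's inequality gives
\[
 \ip{i\ve}Z_s\le-\frac{c_2}2+C\Theta^2A\int_{\mathcal A}|v|^2+C\Theta A^{10}D .
\]
Let $\varpi=b^2\Theta^{-2}A^{-1}$. Since $|\ip{i\ve}Z|\ls\Theta A^3$ and $\Theta^{-1}A^{10}\le A^{-3/2}$,
\begin{equation}\label{rad}
 \bigl(\varpi\ip{i\ve}Z\bigr)_s\le-\frac{c_2}2\varpi+Cb^2\int_{\mathcal A}|v|^2+CA^{-3/2}D .
\end{equation}

\textbf{Step 4.} Upper bound on $b$.

For large $C_2$, set
\[
 J=\mu+\varpi\ip{i\ve}Z-C_2\int_0^be^{-45\eta/b'}\,db' .
\]
We add \eqref{flux2} and \eqref{rad}, and use $D\le Cb_s+C\Gamma$. We have $A^{-3/2}\Gamma=o(\varpi)$, and $N\ls A^{5/2}\nes^2$ by Lemma~\ref{lem:hardy}. Thus
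\[
 J_s\le-c\,(\varpi+A^{-4}N).
\]
By Lemma~\ref{lem:mass} and $g/b^2\to0$,
\[
 (1-\eta)c_1b^2+cN\le J\le(1+\eta)c_1b^2+CN .
\]
Put $j=\sqrt{J/c_1}$. If $CN\le\eta c_1b^2$, then $j\le(1+\eta)b$ and $\varpi\ge e^{-(\pi+45\eta)/j}$. Otherwise $N\gtrsim j^2$. Also $A^4\ls\sqrt s$ by \eqref{blow} and \eqref{basic}. Since $j$ decreases, integration over $[s/2,s]$ gives
\[
 s\min\bigl(e^{-(\pi+45\eta)/j(s)},\,s^{-1/2}j(s)^2\bigr)\ls1 .
\]
Hence $\limsup j\ln s\le\pi+45\eta$. As $\ell\ls s$, the upper bound on $b$ follows, and $N\to0$.
\end{proof}

\section{Classification and existence of blow-up solutions}\label{sec:7}

In this section we prove Theorems~\ref{thm:class} and~\ref{thm:exist}. We first show that the growth assumption forces a steady collapse.

\begin{lemma}\label{lem:bpos}
Let $u$ blow up at $T<\infty$ and be $\eta$-modulated near $T$. If $\lam^2\gtrsim\tau L^{-2\theta}$ and $0\le2\theta<\sigma<1$, then $b\ge g^\sigma$ near $T$.
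\end{lemma}

\begin{proof}
By \eqref{basic}, $g\simeq1/L$. Suppose that $b(t)<b_0\coloneqq g(t)^\sigma$ at a time $t$ close to $T$, and let $t'=T-\tau L$. The interval $[t',t]$ has $s$-length $O(L^{2\theta}\ln L)$. On this interval, $b_s\ge-CL^{-2}$ whenever $b\in[b_0,2b_0]$. Since $L^{2\theta-2}\ln L=o(b_0)$, we conclude that $b\le2b_0$ on $[t',t]$. As $C\Gamma\le|b|/2$, \eqref{lpm} gives $(e^{-2\ell_-})_t\ge-Cb_0$ there. Therefore
\[
 \tau L^{1-2\theta}\ls\lam(t')^2\ls\lam(t)^2+b_0\tau L\ls\tau L^{1-\sigma},
\]
which is false for large $L$.
\end{proof}

Unless stated otherwise, the parameters below are those for $\eta=\eta_0$.

\begin{proposition}\label{prop:dich}
Let $u$ be even with $M(u)<M(Q)+a^*$ and blow up at $T<\infty$. Suppose that $b\ge g^\sigma$ near $T$ for some $\sigma\in[3/4,1)$. If $\delta\le0$ near $T$, then \eqref{AL} holds. Otherwise \eqref{LL} holds and $b^2/g\to\infty$.
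\end{proposition}

\begin{proof}
In the first case, Lemma~\ref{lem:lyap} gives $b/\bar b(\ell)\to1$ with $\bar b(\ell)=\sqrt{2\pi\kappa/\ell}$. In the second, Lemma~\ref{lem:delta} and Proposition~\ref{prop:LL} give $b^2/g\to\infty$ and $|b/\bar b(\ell)-1|\le20\eta$ near $T$, with $\bar b(\ell)=\pi/\ln\ell$. In both cases $|b|+\nes\to0$.

Let $\Phi(x)=e^{-2x}/\bar b(x)$, so that $\Phi'/\Phi\to-2$. By \eqref{lmon},
\[
 -\pt_s\Phi(\ell_+)\ge(2-o(1))\lam^2b/\bar b,\qquad-\pt_s\Phi(\ell_-)\le(2+o(1))\lam^2b/\bar b .
\]
We integrate, using $\tau=\int_s^\infty\lam^2ds$. In the first case $\lam^2\sim2\tau\bar b(\ell)$. Hence $\ell\sim L/2$ and
\begin{equation}\label{lamA}
 \lam^2\sim4\sqrt{\pi\kappa}\,\tau L^{-1/2},
\end{equation}
which is \eqref{AL} by \eqref{norm}.

In the second case, all limit points of $\lam^2\ln L/(2\pi\tau)$ lie within $20\eta$ of $1$. By Lemma~\ref{lem:dec}, $u$ is $\eta$-modulated near $T$ for every $\eta\le\eta_0$. The new parameters satisfy $b\ge g^{3/4}$ by Lemma~\ref{lem:bpos}, so the above argument applies to them. The first case is impossible for them, because \eqref{AL} fails. Letting $\eta\to0$ and using \eqref{norm}, we obtain \eqref{LL}.
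\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Near $T$ the solution lies in $\cT_K$. Combine \eqref{norm}, Lemma~\ref{lem:bpos}, and Proposition~\ref{prop:dich}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
We take $K$ so large that Section~\ref{sec:5} applies in $\cT_K$ with $\sigma=3/4$.

\textbf{Step 1.} Two open sets.

Let $u_0\in\cT_{10K}$. By \eqref{lmon} and \eqref{norm}, the solution stays in $\cT_{2K}$ as long as $b\ge g^{3/4}$. If this inequality never fails, then
\[
 T=\int\lam^2ds\ls\int e^{-2\ell_+}\ell_+^{3/4}\,d\ell_+<\infty,
\]
and Proposition~\ref{prop:dich} applies.

Let $\mathcal O^+$ be the set of $u_0\in\cT_{10K}$ such that, for some $t_0\ge0$, $b>g^{3/4}$ on $[0,t_0]$ and $\delta(t_0)>0$. Let $\mathcal O^-$ be the set of $u_0\in\cT_{10K}$ such that, for some $t_0\ge0$, the solution lies in $\cT_K$ on $[0,t_0]$ and $b(t_0)<g(t_0)^{3/4}$. Both sets are open by continuous dependence. By Lemma~\ref{lem:delta} they are disjoint, and $\mathcal O^+\subset\mathcal U$. Conversely, a solution satisfying \eqref{LL} enters $\mathcal O^+$ by Lemma~\ref{lem:bpos} and Proposition~\ref{prop:dich}. Hence $\mathcal U$ is open.

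\textbf{Step 2.} A path from $\mathcal O^-$ to $\mathcal O^+$.

Take $g_0$ small depending on $M_0$, and $\lam_0=e^{-2\pi/g_0}$. For $b_0\in\mathcal I\coloneqq[0,2\sqrt{\kappa g_0}]$, let $\rho>0$ be determined by $E_{1/g_0}(\rho\Sigma_{b_0,g_0})=0$. By \eqref{Psi}, $\rho=1+O(g_0^2)$. Fix a radial $w\in C_c^\infty(\{1<r<2\})$ with $\|w\|=1$, and set
\[
 v_0=\rho\Sigma_{b_0,g_0}+\nu k^{-1}w(\cdot/k),\qquad u_0=\lam_0^{-1}v_0(\cdot/\lam_0),
\]
where $\nu>0$ is determined by $M(u_0)=M_0$. Then $u_0$ depends continuously on $b_0$.

For $k$ large we have $|E(u_0)|\le1$ on $\mathcal I$, so $u_0\in\cT_{10K}$. Also $\|v_0-\Sigma_{b_0,g_0}\|_*\ls g_0^2$, so the parameters $(\ln\lam,b)$ of $u_0$ differ from $(\ln\lam_0,b_0)$ by $O(g_0^2)$. Thus the left endpoint of $\mathcal I$ gives a datum in $\mathcal O^-$ and the right endpoint one in $\mathcal O^+$. If $u_0$ satisfies $b\ge g^{3/4}$ and $\delta\le0$, the contribution of $w$ to the local mass $\mu$ of Section~\ref{sec:5} tends to zero uniformly as $k\to\infty$. By \eqref{massP} we may therefore fix $k$ so that
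\begin{equation}\label{n0}
 n(0)\le2c_1g(0)^{3/2}
\end{equation}
for all such data.

\textbf{Step 3.} The threshold solution.

Choose $b_0$ in the relative boundary of $\{b_0\in\mathcal I\colon u_0\in\mathcal O^+\}$, which is nonempty by connectedness. Then $u_0\notin\mathcal O^+\cup\mathcal O^-$. By Step~1, $b\ge g^{3/4}$ at all times and $T<\infty$.

We claim that $\delta\le0$ at all times. This holds at $s=0$, as $u_0\notin\mathcal O^+$. If the claim fails, let $s_1=\inf\{s\colon\delta(s)>0\}$. Then $\delta(s_1)=0$, and $b>g^{3/4}$ on $[s_1,\infty)$ by Lemma~\ref{lem:delta}. Since $u_0\notin\mathcal O^+$, we have $b=g^{3/4}$ at some $s_2<s_1$. Lemma~\ref{lem:lyap} on $[0,s_1]$ and \eqref{n0} give
\[
 0=\delta(s_1)\le\delta(s_2)+Cg(s_2)^{3/2}=-\kappa g(s_2)+Cg(s_2)^{3/2}<0 .
\]
This contradiction proves the claim, and Proposition~\ref{prop:dich} gives \eqref{AL}.
\end{proof}

\section{Global existence at the critical mass}\label{sec:8}

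In this section we prove Theorem~\ref{thm:min}. By Lemma~\ref{lem:dec} and time reversal, it suffices to exclude a radial solution with $M(u)=M(Q)$ which blows up at $T<\infty$. Let $u$ be such a solution. All estimates are for times close to $T$. Lemma~\ref{lem:mass} with $\chi\equiv1$ gives
\begin{equation}\label{mm}
 b^2+\nes^2+\|\ve\|^2\ls g\ls1/L .
\end{equation}
In particular $\Gamma\ls g^3$, and all the mass concentrates at the origin. We first show that $u$ must follow the anomalous law.

\begin{lemma}\label{lem:var}
We have $\int^\infty(g^2+\nes^2)\,ds<\infty$ and $V\coloneqq\|xu\|^2\ls\tau$.
\end{lemma}

\begin{proof}
Let $a\in C_c^\infty$ be radial and nonnegative with $a=|x|^2$ for $|x|\le5$, and let $V_a=\int a|u|^2$. By \eqref{locvir} and Lemma~\ref{lem:ext}, $V_a''=\frac2\pi|q_u|^2+O(1)$. Since $V_a\ge0$ and $V_a\to0$, we have $\liminf_{t\to T}V_a'\le0$. Thus $\int^\infty|q_v|^2ds=\int^T|q_u|^2dt<\infty$. Now
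\begin{equation}\label{qv}
 cg^2-g\nes^2\le|q_v|^2\le Cg^2+2g\nes^2,
\end{equation}
and \eqref{vir} gives $\int\nes^2ds\ls1+\int g^2ds$ on every interval. As $g\to0$, the first assertion follows.

Fix $t$, and let $\vartheta=\min((|x|-\sqrt\tau)_+,R)$. For $t'\ge t$, \eqref{basic} and the decay of $\Sigma$ give
\[
 \Bigl|\frac d{dt'}\|\vartheta u(t')\|\Bigr|\le2\|\nabla u(t')\|_{L^2(|x|>\sqrt\tau)}\ls\frac{\|\ve(t')\|_*}{\lam(t')}+\frac1{\sqrt\tau}.
\]
The integral of the right side over $[t,T)$ is $O(\sqrt\tau)$ by the first assertion, and $\|\vartheta u(t')\|\to0$ as $t'\to T$. Let $R\to\infty$.
\end{proof}

\begin{lemma}\label{lem:mmA}
The solution satisfies \eqref{lamA}, and $|x||u(t,x)|\ls1$.
\end{lemma}

\begin{proof}
Let $I=V'+8c_1b$. By \eqref{orth},
\[
 V'=-4\ip{i\Lam v}v=-2b\|yP\|^2-4\ip{i\Lam\ve}\ve .
\]
Since $\|y\ve\|\ls\sqrt\tau/\lam$, we obtain $I^2\ls\tau\lam^{-2}(\nes^2+g^3)$. On the other hand, \eqref{virial} and \eqref{vir} give
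\[
 I_s=16\lam^2E+\frac2\pi|q_v|^2+8c_1b_s\ge c\nes^2-Cg^3,
\]
because the terms $\pm\frac2\pi Q(0)^2g^2$ cancel. Let $e=C'\int_s^\infty g^3ds$ with $C'$ large, so that $0\le e\ls1/L$. Since $ds/dL=\tau/\lam^2$, the function $Y=e-I$ satisfies
\[
 dY/dL\le-c\,(Y-e)^2 .
\]
A negative value of $Y$ would make $Y$ diverge at a finite $L$. Hence $Y\ge0$. The same inequality, applied to $(Y-e(L/2))_+$ on $[L/2,L]$, gives $Y\ls1/L$. Thus $|I|\ls1/L$, and $V'\to0$.

Let $F=\int_s^\infty g^2ds$. Integrating \eqref{virial} from $t$ to $T$ and using \eqref{qv}, we get
\[
 cF-C/L\le-V'\le CF+C/L .
\]
Hence $\lam^2\ls V\ls\tau(F+1/L)$. Since $g^2/\lam^2$ is a decreasing function of $\lam$,
\[
 -\frac{dF}{dL}=\frac{\tau g^2}{\lam^2}\gtrsim\frac1{L^2(F+1/L)} .
\]
Therefore $-\frac d{dL}(F+1/L)^2\gtrsim L^{-2}$, and so $F\gtrsim L^{-1/2}$. It follows that $8c_1b=I-V'\gtrsim L^{-1/2}\gtrsim\sqrt g$. By Proposition~\ref{prop:dich} and $b^2\ls g$, \eqref{lamA} holds.

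Finally, $f$ is radial, so $r^2|f(r)|^2\ls\|yf\|\|\nabla f\|\ls L^{1/4}L^{-1/2}$. Thus $|x||u|=r|v|\ls1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
Let $w(L,z)=\sqrt\tau e^{i|z|^2/8}u(t,\sqrt\tau z)$ for $L\ge L_1$, with $L_1$ large and fixed. In this proof $r=|z|$, and $\psi=\sqrt rw$. For $r>0$,
\[
 i\psi_L=-\psi_{rr}-\Bigl(\frac{r^2}{16}+\frac1{4r^2}+|w|^2\Bigr)\psi,\qquad r|w|\ls1,\qquad\|zw\|\ls1 .
\]
Let $a$ be smooth and vanish near $0$, with $a''=\vartheta^2$ nondecreasing and eventually constant. For $m(L)=\int a|\psi|^2dr$, the usual virial identity is
\[
 m''=\int4a''|\psi_r|^2+\Bigl(-a''''+\frac{ra'}4-\frac{a'}{r^3}-\Bigl(a''+\frac{a'}r\Bigr)|w|^2\Bigr)|\psi|^2\,dr .
\]
We have
\[
 \int4a''|\psi_r|^2-a''''|\psi|^2=\int4|(\vartheta\psi)_r|^2+2(\vartheta\vartheta''-\vartheta'^2)|\psi|^2,
\]
and $a\le ra'\le r^2a''$. Hence, with $C_*$ independent of $a$,
\begin{equation}\label{carl}
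 m''-\frac m{16}\ge\int\mathcal W|\psi|^2dr,\qquad\mathcal W\coloneqq2(\vartheta\vartheta''-\vartheta'^2)+\frac3{16}ra'-C_*\frac{a''}{r^2}.
\end{equation}

Let $L_0$ be large, $\rho=L_0^{-1/4}$, and $k=L_0^{1/3}$. Let $\zeta$ be smooth and nonincreasing, with $\zeta=1$ on $[0,1]$, $\zeta=0$ on $[2,\infty)$, and $|\zeta'|\le2$. We choose
\[
 \vartheta=\bigl(1-\zeta(r/\rho)\bigr)e^{\Phi/2},\qquad\Phi'=k\Bigl(1-\frac\rho r\Bigr)\zeta\Bigl(\frac r{10k}\Bigr),\qquad\Phi(2\rho)=0 .
\]
Then $\Phi\le20k^2$, and $\mathcal W\ge-C\rho^{-2}$ for $r\le2\rho$. For $r\ge2\rho$,
\[
 \mathcal W=e^\Phi\Bigl(\Phi''+\frac{3ra'}{16a''}-\frac{C_*}{r^2}\Bigr)\ge\frac{e^\Phi}{r^2}.
\]
Indeed, if $r\le10k$, then $\Phi''=k\rho/r^2$ and $k\rho\to\infty$. If $r\ge10k$, then $\Phi''\ge-1/5$, while $\Phi'\le k$ gives $a'\ge a''/(2k)$.

On $[3\rho,4\rho]$ we have $\Phi\ge k\rho/2$. For $L\in[L_0,L_0+1]$, \eqref{lamA} gives $\lam/\sqrt\tau\simeq\rho$, so $\int_{3\rho}^{4\rho}|\psi|^2dr\gtrsim1$ by \eqref{mm}.

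Multiply \eqref{carl} by $e^{-|L-L_0|/4}$ and integrate over $[L_1,\infty)$. The left side becomes $-m(L_0)/2$ plus boundary terms. By Lemmas~\ref{lem:var} and~\ref{lem:mmA}, $m$ and $m'$ are bounded by $e^{20k^2}$ times a polynomial in $L$ and $L_0$, so the terms at infinity vanish. We arrive at
\[
 \rho^{-2}\bigl(ce^{k\rho/2}-C\bigr)\ls L_0^Ce^{20k^2-L_0/4}.
\]
Since $k\rho=L_0^{1/12}$ and $k^2=L_0^{2/3}$, the left side tends to infinity and the right side to zero as $L_0\to\infty$. This contradiction proves the theorem.
\end{proof}

\appendix
\section{Properties of the flow}\label{sec:A}

By \cite[Proposition~1.1 and Appendix~B]{FGI}, \eqref{NLS} has a unique local solution in $C_tH^1_\al\cap C^1_tH^{-1}_\al$, which conserves $M$ and $E$. The existence time is uniform on bounded sets of data. The Strichartz estimates in \cite[Appendix~A]{FGI} give Lipschitz dependence in $C_tL^2$ for bounded families of solutions, and hence continuous dependence in $C_tL^4$. The conservation laws then give convergence of the $H^1_\al$-norms, and so continuous dependence in $H^1_\al$.

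If $xu_0\in L^2$, then $V=\|xu\|^2$ is of class $C^2$ and \cite[Section~3]{FN}
\begin{equation}\label{virial}
 V'=4\Im\int\bar u\,x\cdot\nabla u,\qquad V''=16E(u)+\frac2\pi|q_u|^2 .
\end{equation}
Away from the origin, $u$ is an $H^1_{\rm loc}$ solution of the free cubic equation. The usual virial identity therefore holds for weights vanishing near the origin. Let $a\in C_c^\infty$ be radial with $a=|x|^2$ for $|x|\le5$. Subtracting the identity for $|x|^2-a$ from \eqref{virial}, we obtain for radial $u$
\begin{equation}\label{locvir}
 V_a''=16E+\frac2\pi|q_u|^2+\int_{|x|>5}4(a''-2)|\nabla u|^2-\Delta^2a\,|u|^2-(\Delta a-4)|u|^4 .
\end{equation}
By density and continuous dependence, \eqref{locvir} holds for all radial data in $H^1_\al$.

\section{Regularity away from the origin}\label{sec:B}

\begin{lemma}\label{lem:ext}
Let $u$ be a radial solution on $[0,T)$, $T<\infty$, such that $\|u(t)\|_{L^2(|x|>1)}\to0$ as $t\to T$. Then $\|u(t)\|_{H^1(|x|>5)}$ is bounded.
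\end{lemma}

\begin{proof}
On $r>1$ the function $\psi=\sqrt ru$ solves $i\psi_t+\psi_{rr}=U\psi$, where $U=-1/(4r^2)-|\psi|^2/r$ is bounded in $L^\infty_tL^1_r$. Let $1\le R<R'\le5$ and $d=R'-R$. Let $\chi$ be a cutoff equal to $0$ for $r\le R$ and $1$ for $r\ge R+d/2$. Then $w=\chi\psi$ satisfies, on $\R$,
\[
 iw_t+w_{rr}=F_1+F_2,\qquad F_1=2(\chi'\psi)_r-\chi''\psi,\qquad F_2=\chi U\psi .
\]
Let $P_\pm$ be the projections onto $\pm\xi>0$. Solving for $P_-w$ from a time $t_0$ and for $P_+w$ from a time $t_1\in(t_0,T)$, we get
\begin{equation}\label{inout}
\begin{aligned}
 w(t)={}&P_-e^{i(t-t_0)\pt_r^2}w(t_0)+P_+e^{i(t-t_1)\pt_r^2}w(t_1)\\
 &+\int_{t_0}^{t_1}\mathcal K(t-t')*(F_1+F_2)(t')\,dt',
\end{aligned}
\end{equation}
where $\mathcal K(t,x)=\frac{\operatorname{sgn}t}{2\pi i}\int_{t\xi<0}e^{ix\xi-it\xi^2}d\xi$. By van der Corput's lemma, $|\mathcal K|\ls|t|^{-1/2}$. For $x>0$, rotating the contour by $\pi/4$ gives $|\pt_x^j\mathcal K|\ls x^{-1-j}$, uniformly in $t$. Thus the contribution of $F_1$ is $O(d^{-C})$ in $L^\infty_tH^1(R',\infty)$.

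We use the standard iteration lemma: if a bounded function $X\ge0$ on $[R_0,R_0+1]$ satisfies $X(R')\le C(R'-R)^{-C}+\frac12X(R)$ for all $R<R'$, then $X(R_0+1)$ is bounded in terms of $C$ only.

First let $X(R)=\|\psi\|_{L^2(t_0,t_1;L^\infty(R,\infty))}$, which is finite. We have $\|F_2\|_{L^1}\ls\|\psi\|_{L^\infty(R,\infty)}$. By the $L^4_tL^\infty_r$ Strichartz estimate and Young's inequality,
\[
 X(R')\le Cd^{-C}+C(T-t_0)^{1/2}X(R).
\]
For $t_0$ close to $T$, it follows that $X(2)$ is bounded uniformly in $t_1$.

For $R\ge2$ we may now let $t_1\to T$ in \eqref{inout}. The second term disappears by the hypothesis, and
\[
 \|\psi(t)\|_{L^\infty(R+1,\infty)}\ls1+\int_{t_0}^T|t-t'|^{-1/2}\|\psi(t')\|_{L^\infty(R,\infty)}\,dt' .
\]
Two applications of Young's inequality show that $\psi$ is bounded for $r\ge4$.

Finally, let $\pt^h$ be the forward difference quotient in $r$, and for $R\in[4,5]$ let $X(R)=\sup_{[t_0,T)}\|\pt^h\psi\|_{L^2(R,\infty)}$, which is finite. Since $\psi$ is bounded, $\|\pt^hF_2\|_{L^2}\ls X(R)+d^{-1}$. Hence
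\[
 X(R')\le C_{t_0}d^{-C}+C(T-t_0)X(R).
\]
After moving $t_0$ closer to $T$, we obtain a bound on $X(5)$ independent of $h$. This proves the lemma.
\end{proof}

\end{document}
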